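\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\tl}{\mathsf t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title[\L ojasiewicz estimates at all energy levels]{\L ojasiewicz estimates at all energy levels of harmonic spheres in generic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed manifold of dimension at least three with a generic smooth metric. We prove that the energy of any map $S^2\to N$ of bounded energy is quantised up to an error controlled by its tension. The energy lies at most $C\|\tau\|_{L^2}^\gamma$ above a point of a fixed discrete set, where $\gamma>1$, and at most $C\|\tau\|_{L^2}/\log(2+\|\tau\|_{L^2}^{-1})$ below it. There is no restriction on the number of bubbles or on their branching. This extends Rupflin's results on the level $2E_{\min}$ and on single bubbles to the whole spectrum. It implies that every harmonic map flow from $S^2$ into a generic target converges.
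\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a closed smooth Riemannian manifold of dimension $n\ge3$. For a smooth map $u$ from the round sphere to $N$, with tension field $\tau(u)$, we write
$$E(u)=\frac12\int_{S^2}|du|^2,\qquad \TT(u)=\|\tau(u)\|_{L^2(S^2)}.$$
The energy spectrum $\Xi$ is the set of energies of non-constant harmonic spheres, and $E_{\min}$ is its least element. Let $\Xi^+$ be the set of finite sums of elements of $\Xi$, including $0$. A sequence with bounded energy and $\TT(u_k)\to0$ is called almost harmonic. By \cite{DT,QT,LW} it subconverges to a bubble tree with no loss of energy and no necks, so its energies accumulate only in $\Xi^+$.

Two questions arise: is this set discrete, and how fast do the energies approach it? For analytic targets, discreteness was conjectured by Simon and Lin \cite{Lin}, and Simon's inequality \cite{S83} answers both questions in the absence of bubbling. For general smooth targets $\Xi$ can have accumulation points.

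Rupflin \cite[Theorem 1.1]{R} proved that $2E_{\min}$ is not an accumulation point of $\Xi$ if $N$ is an analytic $3$-manifold whose least energy spheres are unbranched, non-degenerate and transversal. She deduced this from \L ojasiewicz estimates near trees with one bubble, and stated both conclusions for generic $3$-manifolds in \cite[Corollary 1.2]{R}. Recent notes of Yin \cite{Y} show that, for any analytic target, harmonic spheres converging to a non-constant body and one bubble eventually have constant energy. For the round target $S^2$, estimates with arbitrarily many bubbles were proved by Topping \cite{T97,T04} and Waldron \cite{Wa}.

We prove an estimate for generic targets which holds at every level, in every dimension and near every bubble tree.

\begin{thm}\label{thm:main}
Let $N$ be a closed manifold of dimension $n\ge3$. For every metric in a residual subset of the $C^\infty$ metrics on $N$, and every $\Lambda<\infty$, the following holds.

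The harmonic spheres of energy at most $\Lambda$ have only finitely many images, and $\Xi^+\cap[0,\Lambda]$ is finite. Moreover there are $C<\infty$ and $\gamma>1$ such that for every smooth $u:S^2\to N$ with $E(u)\le\Lambda$ there is $E^*\in\Xi^+$ with
\begin{equation}\label{eq:main}
-\frac{C\,\TT(u)}{\log(2+\TT(u)^{-1})}\ \le\ E(u)-E^*\ \le\ C\,\TT(u)^\gamma .
\end{equation}
\end{thm}

The point of the theorem is \eqref{eq:main}; the finiteness is what the proof gives when $\TT=0$. The asymmetry in \eqref{eq:main} comes from necks that carry a flux, as a catenoid does. We show that such necks can only \emph{lower} the energy, and that all other contributions are $O(\TT^\gamma)$. A gradient flow approaches its limiting energy from above, so it needs only the upper bound.

\begin{cor}\label{cor:flow}
Let $g$ be as in Theorem \ref{thm:main}, and let $u(t):S^2\to N$ be Struwe's solution \cite{St} of the harmonic map flow with arbitrary smooth initial data. There are a harmonic map $u_\infty$ and constants $C,\beta>0$ such that
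$$\|u(t)-u_\infty\|_{L^2}\le Ct^{-\beta}.$$
The convergence is smooth away from a fixed finite set.
\end{cor}

For some smooth targets the limit of the flow is not unique \cite{T97}, so a hypothesis on $g$ is needed.

Theorem \ref{thm:main} rests on a statement about arbitrary smooth metrics. The non-constant components of a bubble tree can be written as $f\circ\pi$, where $\pi$ is a branched cover and $f$ is injective on a dense set. In Section \ref{sec:config} we define when $f$ is \emph{regular}, which is a general position condition. We also define when a normal Jacobi field on $\pi$ is \emph{balanced}, which means that it exerts no net force on the branch values.

\begin{thm}\label{thm:local}
Let $g$ be any smooth metric. Let $(u_k)$ be an almost harmonic sequence converging to a bubble tree of energy $E^*>0$ with non-constant components $f\circ\pi$. Suppose that $f$ is regular and that $\pi$ carries no non-zero balanced Jacobi field.

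Then \eqref{eq:main} holds for all large $k$, with $C$ and $\gamma>1$ independent of $k$. If the $u_k$ are harmonic, then for large $k$ each of them is a branched cover of one component of $f$.
\end{thm}

Multiple covers are allowed to be degenerate. For $n=3$, the map $f$ itself may have simple branch points. Moore's theorem \cite{M} removes these generically for $n\ge4$. For $n=3$ they have index zero, as in the theory of B\"ohme and Tromba \cite{BT}, and we treat them directly.

We do not determine the best $\gamma$, nor whether the lower bound is optimal. The one-bubble estimates in \cite{R} use a weaker, M\"obius invariant norm of the tension, so they are not special cases of \eqref{eq:main}.

\medskip\noindent
\textbf{Outline of the paper.}
We measure the distance from $u_k$ to the image of $f$ by an excess $\EE^2$. If $\EE^2\gg\TT$, we divide the displacement by $\EE$, prove that the excess does not concentrate, and obtain a balanced Jacobi field. This scheme comes from the regularity theory of minimal varieties, see in particular \cite{S93}. If $\EE^2\le C\TT$, we compute the energy by scaling identities. Section \ref{sec:config} contains the set-up and Section \ref{sec:key} states four lemmas, from which the results above follow in Section \ref{sec:proofs}. The lemmas are proved in Sections \ref{sec:excess}--\ref{sec:generic}.

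\section{Limit configurations and scales}\label{sec:config}

\subsection{Regular configurations}
Let $\Sigma$ be a finite disjoint union of round spheres and projective planes. A harmonic map $f:\Sigma\to N$ is weakly conformal. We call it \emph{simple} if the points $x$ with $df(x)\ne0$ and $f^{-1}(f(x))=\{x\}$ are dense. Its normal bundle $\nu$ extends smoothly over the branch points.

A \emph{cover} is a weakly conformal surjection $\pi:S\to\Sigma$ from a finite disjoint union of spheres which is non-constant on each of them. By \cite{GOR} and unique continuation, every finite family of non-constant harmonic spheres factors as $f\circ\pi$ with $f$ simple. Two spheres sharing an open piece of surface cover the same component.

\begin{defn}
Let $P_1,\dots,P_l$ be $2$-planes in a Euclidean space. Choose $e_j\in P_j\otimes\C$ with orthonormal real and imaginary parts, and put $e_{l+j}=\bar e_j$. The planes are \emph{exceptional} if there are rational functions $a_1,\dots,a_{2l}$, with pairwise disjoint sets of poles in $\hat\C$ and at least two of them non-constant, such that
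\begin{equation}\label{eq:null}
\textstyle\sum_{i,j}(e_i\cdot e_j)\,a_i'a_j'=0 .
\end{equation}
The dot denotes the complex bilinear product.
\end{defn}

\begin{defn}
A simple harmonic map $f$ is \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] Branch points occur only if $n=3$. At each branch point $x$ we have $f^{-1}(f(x))=\{x\}$, and $\partial_z^2f,\partial_{\bar z}^2f,\partial_z^3f$ are linearly independent over $\C$.
\item[(R2)] At every other point of $f(\Sigma)$, the normal spaces of the sheets through it are linearly independent and their tangent planes are not exceptional.
\end{enumerate}
\end{defn}

For a section $\phi$ of $\pi^*\nu$, let $Q(\pi,\phi)$ be half the second variation of area of $f\circ\pi$. This also makes sense after $\pi$ is composed with a diffeomorphism of $\Sigma$. A \emph{Jacobi field} on $\pi$ is a critical point $\phi\in W^{1,2}(S)$ of $Q(\pi,\cdot)$; it is smooth.

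A smooth vector field on $N$ is \emph{admissible} if it is tangent to all sheets of $f$ and vanishes near the branch values of $f$. Its flow $\Psi_t$ acts on $\Sigma$ and on the quotient bundle $\nu$.

\begin{defn}
A Jacobi field $\phi$ is \emph{balanced} if $\frac d{dt}\big|_{t=0}Q(\Psi_t\circ\pi,\Psi_{t*}\phi)=0$ for every admissible vector field.
\end{defn}

\subsection{The cylindrical metric}
Let $u_k$ converge to a bubble tree, and choose $s_k>0$ with
$$\TT(u_k)\le s_k^2\to0 .$$
We usually omit $k$ and pass to subsequences freely. Constants do not depend on $k$.

Let $x_v$ and $\lambda_v$ be the centres and scales of the components, with scale $1$ for the body. Using chordal distances, set
$$\lambda(z)^{-2}=\sum_v(|z-x_v|^2+\lambda_v^2)^{-1},\qquad \sigma=\lambda^{-2}g_{S^2}.$$
The metrics $\sigma$ have uniformly bounded geometry, and $\int(|K_\sigma|+\lambda)\,d\sigma\le C$. By the energy identity, $u$ has uniformly small energy on small $\sigma$-discs. The sphere is a union of boundedly many sets of bounded $\sigma$-diameter and boundedly many round annuli of small energy, on each of which $\lambda$ is comparable to the radius.

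From now on, pointwise norms on the domain and the tension refer to $\sigma$. We write $\varrho=|du|$ and denote the Hopf differential by $\Phi$.

\begin{lemma}\label{lem:smooth}
We can modify $u$, keeping its limit and changing its energy by $O(s^4)$, so that
\begin{equation}\label{eq:smooth}
|\nabla^jdu|\le C_j,\quad |\nabla^j\tau|\le C_js^2\lambda,\quad |\Phi|\le Cs^2\lambda,\quad \int_D|\Phi|\le Cs^2\diam D
\end{equation}
for all $j$ and all measurable $D\subset S^2$, where $\diam$ is the round diameter. Harmonic maps are left unchanged.
\end{lemma}

\begin{proof}
Embed $N$ isometrically in a Euclidean space. Cover $S^2$ by $\sigma$-discs $D_i$ of a fixed small radius whose triples have bounded overlap, and put $t_i=\|\tau\|_{L^2(2D_i,\sigma)}$. Then $\sum t_i^2\sup_{D_i}\lambda^{-2}\le Cs^4$.

By $\eps$-regularity \cite{DT}, $u$ is close to a constant in the scale invariant $W^{2,2}$ norm on $2D_i$. The inverse function theorem gives a harmonic map $h_i$ with the same boundary values and $\|u-h_i\|_{W^{2,2}}\le Ct_i$. Interior estimates bound all derivatives of $h_i-h_j$ on $D_i\cap D_j$ by a multiple of $t_i+t_j$.

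Patch the $h_i$ by a partition of unity and project to $N$. The new map satisfies the first two bounds and has $\TT\le Cs^2$. Its difference $\xi$ from $u$ has normal part $O(|\xi|^2)$, so the energy changes by $O(\sum t_i^2)$.

For the new map, $\bar\partial\Phi$ has round $L^1$ norm at most $Cs^2$. The sphere has no holomorphic quadratic differentials, so the Cauchy representation gives the last bound. The third then follows by interior estimates.
\end{proof}

Let $T$, $dA$, $A$ and $H$ be the tangent plane, area element, second fundamental form and mean curvature of the surface $u$. For a domain $U\subset S^2$ and a vector field $W$ on $N$,
\begin{equation}\label{eq:FV}
\int_U\langle\nabla_{du}W,du\rangle=\oint_{\partial U}\langle W,\partial_nu\rangle+O(s^2\sup|W|).
\end{equation}
The integrand on the left differs from $\dv_TW\,dA$ by $O(|\Phi||\nabla W|)$. In particular
\begin{equation}\label{eq:stat}
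\Big|\int_{S^2}\dv_TW\,dA\Big|\le Cs^2\|W\|_{C^1}.
\end{equation}
Where $\mu:=|\Phi|/\varrho^2$ is small, the energy density is $(1+O(\mu^2))\,dA$. There we may also replace $\partial_nu$ in \eqref{eq:FV} by the unit conormal of the surface, integrated by arc length in $N$, with an error $O(\mu|W|)$ in the integrand.

\section{Key lemmas}\label{sec:key}

The first lemma says that above the length scale $s$ the map behaves like a minimal surface of bounded total curvature.

\begin{lemma}\label{lem:structure}
There are sets $Z=Z_k\subset u_k(S^2)$ of bounded cardinality such that, with $d=\dist(u,Z)$, the following hold.
\begin{enumerate}
\item[(a)] The energy of $u$ in the preimage of any ball of radius $r\ge s$ is at most $Cr^2$.
\item[(b)] On $\{d\ge Cs\}$ the map $u$ is an immersion, and
$$|A|\le C/d,\qquad \mu\le Cs^2/d^2,\qquad |H|\le Cs^2/d^3 .$$
\item[(c)] Suppose that $d_k=d(z_k)\to0$ and $d_k/s_k\to\infty$. There are M\"obius maps $M_k$ with $M_k(0)=z_k$ such that, in normal coordinates at $u_k(z_k)$, the maps $d_k^{-1}u_k\circ M_k$ subconverge smoothly off a finite set not containing $0$. The limit $X$ is a conformal harmonic map to $\R^n$, with $\partial X$ rational and $dX(0)\ne0$.
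\end{enumerate}
These statements persist if boundedly many points of $N$ are added to $Z$.
\end{lemma}

By (b), each point with $d\ge 2Cs$ has a neighbourhood which is a graph over a disc of radius $cd$ in its tangent plane.

We often group boundedly many points of a metric space into \emph{clusters}. Given $r>0$ and $K>2$, the pigeonhole principle gives $r'\in[r,Cr]$ such that no two of the points have distance in $[r',Kr']$. The points then fall into groups of diameter less than $r'$ which are $Kr'$ apart.

Now let $\omega=f\circ\pi$ be the non-constant part of the limit, with $f$ regular. Let $\PP\subset f(\Sigma)$ be a finite set containing the images of the nodes of the tree, the branch values of $\omega$ and the limits of $Z_k$. Add $\PP$ to $Z_k$. By the no-neck property, away from $\PP$ the surface $u_k$ is the normal graph over $\omega$ of a section $\phi_k$. These sections tend to zero smoothly on compact subsets of $S\setminus\omega^{-1}(\PP)$.

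Near each $p\in\PP$ we define neighbourhoods $U_\rho(p)$ and an excess density $e$.

If $p$ is not a branch value of $f$, choose coordinates centred at $p$ in which all sheets are linear subspaces. Let $U_\rho$ be the coordinate ball. Let $e$ be the squared distance, in the Grassmann bundle, from $T$ to the set of tangent planes of the sheets.

If $p$ is a branch value of $f$, choose a local foliation by minimal surfaces $\{y=\mathrm{const}\}$ whose leaf through $p$ is tangent to $f$. It exists by the implicit function theorem, compare \cite{W87}. Choose $w\in\C$ constant along the orthogonal trajectories. By minimality the area form of the leaves is independent of $y$. We can therefore arrange that it is $dw_1\wedge dw_2$, and that $g$ is Euclidean at $p=(0,0)$. A graph $y(w)$ then has area element $1+G(w,y,\nabla y)$, where
$$G(w,y,\xi)=\sqrt{1+a^{ij}(w,y)\xi_i\xi_j}-1,\qquad a^{ij}(0)=\delta^{ij}.$$
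The cubic Taylor polynomial of $f$ at the branch point is harmonic. Hence (R1) shows that $f$ is a two-valued graph
\begin{equation}\label{eq:h}
h_\pm(w)=\pm\re(c_0w^{3/2})+O(|w|^2),\qquad c_0\ne0,
\end{equation}
where the $j$th derivatives of the error are $O(|w|^{2-j})$. Let $T_\pm(w)$ be its tangent planes, and put
$$U_\rho=\{|w|<\rho,\ |y|<\rho\},\qquad e=\min_\pm\big(\dist(T,T_\pm)^2+|w|\,|y-h_\pm|^2\big).$$

An integral over a subset of $N$ means the integral over its preimage under $u$, with respect to $dA$. Fix a small $\rho_0>0$. Let $\eps$ be the $L^2$ norm of $\phi_k$ outside the sets $U_{\rho_0/2}(p)$, and define
$$\EE^2=s^2+\eps^2+\sum_{p\in\PP}\int_{U_{2\rho_0}(p)}e .$$
Then $\EE\to0$. Up to a term $O(s^2)$, the section $\phi_k$ solves a linear system whose coefficients converge to those of the Jacobi operator. Hence
\begin{equation}\label{eq:outer}
\|\phi_k\|_{C^1}\le C(\eps+s^2)\quad\text{outside the sets }U_{\rho_0}(p).
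\end{equation}

\begin{lemma}\label{lem:jacobi}
If $\EE_k/s_k\to\infty$, then $\pi$ carries a non-zero balanced Jacobi field.
\end{lemma}

\begin{lemma}\label{lem:energy}
If $\EE_k\le Cs_k$, then along a subsequence there is $c>0$ with
$$-Cs^2/|\log s|\le E(u)-E(\omega)\le Cs^{2+c}.$$
\end{lemma}

\begin{lemma}\label{lem:generic}
For a residual set of metrics, every simple harmonic map $f:\Sigma\to N$ is regular and none of its covers carries a non-zero balanced Jacobi field.
\end{lemma}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Suppose first that infinitely many $u_k$ are harmonic but do not cover a component of $f$. Take a disc in $S$ on which $\omega$ is an embedding and the convergence is smooth. By unique continuation, $\phi_k$ vanishes on no subdisc. We may thus choose $s_k$ so small that $\|\phi_k\|_{L^2(D)}/s_k\to\infty$ for every subdisc $D$ in a countable base. Then $\EE_k/s_k\to\infty$, contradicting Lemma \ref{lem:jacobi}. This proves the last assertion. Covers of the components of $f$ have a discrete set of energies, so the harmonic $u_k$ eventually have energy $E^*$.

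For the remaining $u_k$ take $s_k^2=\TT(u_k)$ and apply Lemma \ref{lem:smooth}. By Lemmas \ref{lem:jacobi} and \ref{lem:energy}, every subsequence has a further subsequence satisfying \eqref{eq:main} with some $C$ and $\gamma>1$. So there is no subsequence whose $j$th term violates \eqref{eq:main} with $C=j$ and $\gamma=1+1/j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $g$ as in Lemma \ref{lem:generic}. By compactness and Theorem \ref{thm:local}, no sequence of harmonic spheres of bounded energy has pairwise distinct images. The energies belonging to one image are multiples of its area. This gives the finiteness statements.

Suppose that $u_k$ violates \eqref{eq:main} for every $E^*\in\Xi^+$, with $C=k$ and $\gamma=1+1/k$. Taking $E^*=0$ shows that $\TT(u_k)\to0$, so a subsequence converges to a bubble tree. Theorem \ref{thm:local} excludes a limit of positive energy. If $E(u_k)\to0$, then $\|\nabla^2u\|_{L^2}\le C\TT(u)+C\|du\|_{L^4}^2$ and interpolation give $E(u_k)\le C\TT(u_k)^2$. This is again a contradiction.
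\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
We argue as in \cite{S83,T04}. The flow is smooth for large $t$, and its energy decreases to some $E_\infty\in\Xi^+$. Put $a=E(u(t))-E_\infty$, so that $a'=-\TT^2$. Since $\Xi^+$ is discrete, \eqref{eq:main} gives $a\le C\TT^\gamma$ for large $t$, and we may assume $\gamma<2$. Hence
$$a\le Ct^{-\gamma/(2-\gamma)},\qquad \int_t^\infty\|\partial_tu\|_{L^2}\le Ca(t)^{1-1/\gamma}.$$
This proves the $L^2$ convergence, and the limit is harmonic.

For $\zeta\in C^1(S^2)$, the time derivative of $\int\zeta|du|^2$ is $O(\TT+\TT^2)$, which is integrable. So the energy measures converge. Their limit is the energy measure of $u_\infty$ plus finitely many atoms. Away from the atoms, the $\eps$-regularity of \cite{St} gives smooth convergence.
\end{proof}

\section{Estimates on the excess}\label{sec:excess}

\subsection{Proof of Lemma \ref{lem:structure}}
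Insert the usual radial fields in \eqref{eq:stat}. The derivative of the smoothed area ratio at radius $r$ acquires an error $O(s^2r^{-3})$, whose integral over $r\ge s$ is bounded. Energy and area differ by $O(s^2)$, so (a) follows.

Put $\varpi=\log(\varrho^2+s^2)$. In two dimensions
$$|\nabla\varrho^2|^2\le2\varrho^2|\nabla du|^2+C\varrho^2|\nabla du||\tau|.$$
Bochner's formula and \eqref{eq:smooth} therefore give $\Delta_\sigma\varpi\ge-C(\varrho^2+|K_\sigma|+\lambda)$. As $\Delta\varpi$ has integral zero, $\|\Delta\varpi\|_{L^1}\le C$. By Green's representation, $\int_D|\nabla\varpi|\le C\diam D$ for round discs, in the round metric. Together with $\Delta_\sigma\varpi\ge-C$, this gives the doubling estimate
\begin{equation}\label{eq:doubling}
\sup_{B_{Kr}}\varrho\le C_K\Big(s+\sup_{B_r}\varrho\Big)
\end{equation}
for concentric $\sigma$-balls with $r\le1$.

Consider one of the annuli from Section \ref{sec:config}, in cylindrical coordinates $(t,\theta)$ with $\lambda\asymp e^{-t}$. By the standard neck computation \cite{QT,LW}, the function
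$$I(t)=\int|u_\theta|^2d\theta+Cs^4e^{-2t}$$
satisfies $I''\ge I$. If $I$ is least at $t_0$, then $I(t)\le2I(t_1)e^{-|t-t_1|}$ for $t$ between $t_0$ and $t_1$. Also $|u_t|^2\le|u_\theta|^2+Cs^2\lambda$. Hence $\dist(u(t_1,\theta),u(t_0,0))\le C(I(t_1)^{1/2}+s)$.

Put the points $u(t_0,0)$ into $Z$, together with one image point from each piece of bounded diameter. Fix a small $r_0$. By \eqref{eq:doubling},
\begin{equation}\label{eq:dZ}
d(z)\le C\Big(s+r_0\sup_{B_{r_0}(z)}\varrho\Big).
\end{equation}

Next consider the balls of radius $2^js$, $j\ge0$, which are centred on $u(S^2)$ and have mass greater than $1$ for the push-forward of $|\Delta\varpi|\,d\sigma$. Choose a maximal disjoint family, in order of increasing radius, and add its boundedly many centres to $Z$. If $d(z)\ge4s$, the ball of radius $d(z)/4$ about $u(z)$ then has mass at most $1$. This property and \eqref{eq:dZ} persist when $Z$ is enlarged.

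Suppose $d_k=d(z_k)\gg s_k$. By \eqref{eq:dZ} there are $r_k\le r_0$ with $r_k\sup_{B_{r_k}(z_k)}\varrho=cd_k$, for a fixed $c<1/4$. Rescale this disc to unit size and the target by $d_k^{-1}$. By \eqref{eq:smooth} and \eqref{eq:doubling}, the maps subconverge smoothly to a non-constant conformal harmonic map $X$. A zero of $dX$ at the centre would force $|\Delta\varpi|$ to have mass at least $4\pi-o(1)$ in the disc. So $dX(0)\ne0$.

It follows that $\varrho\ge d/C$ and $|A|\le C/d$ wherever $d/s$ is large. This gives (b), since $|H|\le C(|\tau|\varrho^{-2}+\mu|A|)$.

For (c), let $M_k$ be the dilation just used, in a stereographic coordinate centred at $z_k$. Remove $\infty$ and the limits of $M_k^{-1}(x_v)$ at which $\lambda\circ M_k/\lambda(z_k)$ degenerates. Compact sets in the complement are mapped into $B_{Kr_k}(z_k)$ for some $K$, so \eqref{eq:doubling} gives convergence there.

The function $\log|dX|^2$ is a limit of functions whose Laplacians have bounded mass on the sphere. Its circular means therefore grow at most logarithmically at each puncture, and so do those of its absolute value. By subharmonicity $|dX|$ grows at most polynomially, so $\partial X$ is rational. \qed

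\medskip
In the rest of this section we assume $\EE/s\to\infty$.

\subsection{Normal crossings}
Let $p\in\PP$ not be a branch value of $f$.

\emph{Step 1. For each $\eta>0$, we have $e\to0$ uniformly on $\{d\ge\eta\EE\}$.}

Otherwise $e(z_k)\ge c>0$ at points with $d_k\ge\eta\EE_k$, and necessarily $d_k\to0$. Let $X$ be the limit from Lemma \ref{lem:structure}(c), and let $P_j$ be the tangent planes of the sheets at $p$. By Fatou's lemma, $\int_X\min_j\dist(T,P_j)^2\,dA<\infty$.

At a pole of $\partial X$, the leading coefficient is a null vector and the residue is real. So the pole has order at least two, and the end has infinite area. Its limiting tangent plane must then be some $P_j$. The component of $\partial X$ normal to $P_j$ is square integrable near the pole, hence regular.

Write the remaining part as $\alpha e_j+\beta\bar e_j$. By conformality $\alpha\beta$ is regular, so only one of $\alpha,\beta$ has a pole. Its residue vanishes, because that of $\partial X$ is real.

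Summing principal parts gives $\partial X=\sum_{j\le2l} e_j\,da_j$, with rational functions $a_j$ that have disjoint poles and satisfy \eqref{eq:null}. By (R2), only one of them is non-constant. Thus $X$ is parallel to some $P_j$, contradicting $e(z_k)\ge c$.

\emph{Step 2. A quadratic identity.}

By Step 1, each point of $\{d\ge\eta\EE\}$ is assigned to one oriented sheet, in a locally constant way. Let $\Theta$ be the pull-back of the area form of that sheet under the nearest point projection. Write the sheet as $\{y=0\}$ and $T$ as the graph of a linear map $\xi$, so that $e\asymp|y|^2+|\xi|^2$.

The sheet is minimal, so $\mathcal D(T)=|T|-\Theta(T)$ vanishes to second order at $y=\xi=0$. Its quadratic part is the integrand of $Q$. For an admissible $V$ with flow $\Psi_t$, put
$$K_V(T)=\tfrac d{dt}\big|_{t=0}\mathcal D(\Psi_{t*}T)=\dv_TV-d(\iota_V\Theta)(T).$$
Since the flow preserves $\{y=\xi=0\}$,
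\begin{equation}\label{eq:KV}
|K_V|\le C\|V\|_{C^1}\,e+C\|V\|_{C^2}\,|y|\sqrt e .
\end{equation}

Cluster $Z$ at scale $\eta\EE$. Choose a cut-off function $\chi$ on $N$ which vanishes on $\{d\le\eta\EE\}$, equals $1$ outside disjoint balls of radius $r\le C\eta\EE$ about the clusters, and has $|d\chi|\le C/r$. For $V$ supported in $U_{2\rho_0}$,
$$\int\chi\,d(\iota_V\Theta)=-\int d\chi\wedge\iota_V\Theta .$$
On each ball and for each sheet, we may subtract from $\iota_V\Theta$ a form with constant coefficients, since such a form is closed. So this integral is $O(r^2)$ by Lemma \ref{lem:structure}(a). With \eqref{eq:stat} we obtain
\begin{equation}\label{eq:quad}
\Big|\int\chi K_V\Big|\le C\|V\|_{C^1}(\eta^2\EE^2+s^2).
\end{equation}

\emph{Step 3. Dilation.}

Let $\rho\le\rho_0$. Take $V=\zeta(|x|/\rho)\,x$, where $\zeta$ is supported in $[0,2)$ and equals $1$ on $[0,1]$. In $U_\rho$ the flow fixes $\xi$ and multiplies coordinate areas by $e^{2t}$. Hence $K_V\ge ce-C|y|^2$ there, if $\rho_0$ is small.

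Apply the Michael--Simon inequality \cite{MS} to $\chi\zeta|y|$. The mean curvature term is absorbed, by Lemma \ref{lem:structure}(b) and the smallness of $\rho_0$. This gives
$$\int_{U_\rho}\chi^2|y|^2\le C\rho^2\int_{U_{2\rho}}e+C\int_{U_{2\rho}\setminus U_\rho}e+C\eta^2\EE^2 .$$
The part where $\chi\ne1$ has area $O(\eta^2\EE^2)$. Combining these facts with \eqref{eq:KV} and \eqref{eq:quad}, and using that $\eta$ is arbitrary, we find
\begin{equation}\label{eq:nc}
\int_{U_\rho}e\le C\int_{U_{2\rho}\setminus U_\rho}\big(e+\rho^{-1}|y|\sqrt e\big)+o(\EE^2),
\end{equation}
with $C$ independent of $\rho$.

\subsection{Branch values}\label{sec:branch}
Let $p$ be a branch value of $f$. We prove that
\begin{equation}\label{eq:branch}
\int_{U_{\rho_0}}e\le C\eps^2+o(\EE^2).
\end{equation}

Let $Z'\ni0$ be the set of $w$-coordinates of the points of $Z$ near $p$. In this subsection $d=\dist(w,Z')$, which is at most a constant times the previous $d$. Put $\vartheta=d|w|^{1/2}$. This is comparable to the distance from $Z'$ in the cone metric $|w||dw|^2$.

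Define the tilt by $\tl^2=1-(dw_1\wedge dw_2)(T)^2$. Then $\tl^2\le C(e+|w|)$ and $e\le C(\tl^2+|w|)$. For constants $b,\kappa,\kappa'$, the form of the metric gives
\begin{equation}\label{eq:affine}
\dv_TW=(\kappa+O(|W|))\,\tl^2\qquad\text{for }W=(b,\kappa y+\kappa').
\end{equation}
On a graph, the conormal flux of any field $W=(v,\psi)$ is the flux in the $w$-plane of $v+J_W[y]$, where
$$J_W[y]=Gv+(\psi-v\cdot\nabla y)G_\xi .$$

\emph{Step 1. Graphical estimates.}

On a graphical disc of radius $cd$, the tilt is $C/d$-Lipschitz. Hence $\tl^4d^2\le C(\EE^2+|w|d^2)$. So for a large $M$, the part of the surface over $\{d\ge M\EE\}$ is a covering by graphs of small slope. After enlarging $M$, the number $q$ of sheets equals the number over $|w|=\rho_0$.

Each graph solves a linear elliptic equation with no term of order zero and with right hand side $O(s^2d^{-3})$. Therefore
\begin{equation}\label{eq:slope}
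|\nabla y|\le C(|w|^{1/2}+\EE/d)\qquad\text{on }\{d\ge M\EE\},
\end{equation}
with the corresponding scale invariant H\"older bound for $\nabla y$. For fixed $\eta$ and large $k$, this region contains $\{\vartheta\ge\eta\EE\}$.

Let $D$ be a disc with centre $w_0$ and radius $r$, and suppose $d\ge\max(r/C,M\EE)$ on $\partial D$. The field $W=(w-w_0,0)$ has $\dv_TW\ge\frac12$. By \eqref{eq:FV}, the part of the surface over $D$ satisfies
\begin{equation}\label{eq:column}
\int dA\le Cr^2,\qquad \int\tl^2\,dA\le C\Big(\EE^2+r^2\sup_D|w|\Big).
\end{equation}
This step did not use $\EE/s\to\infty$.

\emph{Step 2. For each $\eta>0$, we have $e/|w|\to0$ uniformly over $\{\vartheta\ge\eta\EE\}$.}

Suppose this fails over points $w_k$. Then $w_k\to0$, and the failure comes from the slope term in $e$. Put $r=d(w_k)$ and $\delta=|w_k|$, so that $\delta r^2\ge\eta^2\EE^2$. Rescale $w-w_k$ by $r^{-1}$ and $y$ by $(r\sqrt\delta)^{-1}$, subtracting constants from $y$ on each component.

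By \eqref{eq:slope} we obtain a $C^1_{\rm loc}$ limit $Y$. It is a harmonic function on a $q$-sheeted covering of $\C\setminus Z_\infty$, where $Z_\infty$ is finite and $0\notin Z_\infty$. Put $\zeta=2\partial_wY$. By \eqref{eq:h}, the rescaled functions $(2\partial_wh_\pm)^2$ converge to a non-zero complex affine function $\ell$. By Fatou's lemma,
\begin{equation}\label{eq:L2}
\int\min_\pm|\zeta\mp\sqrt\ell|^2<\infty .
\end{equation}
We obtain a contradiction by showing that $\zeta^2=\ell$.

By \eqref{eq:L2}, $Y$ extends harmonically over the finite punctures of the covering. The sum $\sum\zeta^2$ over the sheets is locally integrable, so it has at most simple poles.

Apply \eqref{eq:FV} with a constant $W=(b,0)$ over a small rescaled disc about a point of $Z_\infty$. By \eqref{eq:affine} and \eqref{eq:column}, the left side is $O(\delta r^2)$. The error due to $\mu$ on the boundary is $O(s^2/r)$. Both are $o(\delta r)$. Dividing by $\delta r$ gives
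$$\oint\sum\big(\tfrac12|\nabla Y|^2b-(b\cdot\nabla Y)\nabla Y\big)\cdot n=0 .$$
So the residues vanish, and $\sum\zeta^2$ is entire.

The mean value inequality and \eqref{eq:L2} show that $\zeta^2/\ell\to1$ at infinity. Move the origin to the zero of $\ell$, if it has one. On each end we then have $Y=Y_0+\varphi$. Here $Y_0$ is harmonic and homogeneous of degree $1$ or $\frac32$, with $(2\partial_wY_0)^2=\ell$. The function $\varphi$ is harmonic with finite energy, so it extends over the puncture. Hence $\sum\zeta^2-q\ell=O(|w|^{-1/2})$, and so $\sum\zeta^2=q\ell$.

By Fourier expansion, $\int_{|w|=R}Y_0\varphi\,d\theta$ does not depend on $R$. Green's formula therefore gives
$$\int_{|w|<R}\Big(\sum|\zeta|^2-q|\ell|\Big)=\frac R2\frac d{dR}\int_{|w|=R}\sum(Y^2-Y_0^2)\,d\theta\longrightarrow0 .$$
The integrand on the left is $\sum|\zeta^2|-|\sum\zeta^2|\ge0$, so it vanishes. Thus the holomorphic function $\zeta^2/\ell$ is real, and so locally constant. It equals $1$, because every component has an end.

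\emph{Step 3. Anisotropic dilation.}

Cluster $Z'$ in the cone metric. This covers $\{\vartheta<\eta\EE\}$ by boundedly many disjoint discs $D_j$, with centres $w_j$ and radii $r_j$, such that:
\begin{itemize}
\item either $w_j=0$ or $r_j\le|w_j|/2$;
\item $d\ge r_j/C$ on $\partial D_j$;
\item $m_j:=r_j^2(|w_j|+r_j)\le C\eta^2\EE^2$.
\end{itemize}
Let $\Omega$ be the part of the surface over the rest of $\{|w|\le\rho_0\}$. By Step 2, at each point of $\Omega$ the slope is close to that of exactly one branch $h$ of \eqref{eq:h}. Put $\phi=y-h$.

Write $h_\pm=h_a\pm h_s$ and define $V=(v,\frac32y+\beta)$ by
$$v=w+\big(\tfrac32h_s-w\cdot\nabla h_s\big)\frac{\nabla h_s}{|\nabla h_s|^2},\qquad \beta=v\cdot\nabla h_a-\tfrac32h_a .$$
This field is single-valued and tangent to both branches. We have $v=w+O(|w|^{3/2})$ and $\beta=O(|w|^2)$, with the corresponding derivative bounds. On graphs, $\dv_TV\,dA=(\dv v+K[y])\,dw$, where
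$$K=v\cdot G_w+(\tfrac32y+\beta)G_y+G_\xi\cdot\big(\nabla\beta+\tfrac32\xi-(\nabla v)^T\xi\big)+G\dv v .$$
For $|\xi|\le C|w|^{1/2}$ this gives
\begin{equation}\label{eq:Kbounds}
|K|+|K_y|+|K_{yy}|\le C|w|,\quad |K_\xi|+|K_{\xi y}|\le C|w|^{1/2},\quad K_{\xi\xi}=3I+O(\rho_0^{1/2}).
\end{equation}

For every function $y$ we have Noether's identity
$$K[y]=\dv J_V[y]+(\tfrac32y+\beta-v\cdot\nabla y)(G_y-\dv G_\xi).$$
Both factors of the last term vanish at $y=h$. So $K[h]=\dv J_V[h]$, and linearising at $h$ gives $K_y[h]=\dv K_\xi[h]$. Put $B=J_V[h]+\phi K_\xi[h]$. Then $\dv B$ is the first order Taylor polynomial of $K$ at $h$, and \eqref{eq:Kbounds} yields
\begin{equation}\label{eq:coercive}
K[y]-\dv B\ge|\nabla\phi|^2-C|w|\phi^2 .
\end{equation}

The linearised identity also shows that the part of $J_V[y]-B$ which is linear in $\phi$ is divergence free for every $\phi$. Cutting off $\phi$ on one side of a closed curve shows that this part has no flux through the curve. By \eqref{eq:outer}, the flux of $J_V[y]-B$ through $|w|=\rho_0$ is therefore $O(\eps^2+s^4)$.

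The flux of $B$ through each closed curve over $\partial D_j$ is $O(m_j)$. For $J_V[h]$ and $K_\xi[h]$ this follows from the divergence theorem and \eqref{eq:Kbounds}. Along the curve $\phi$ is bounded and varies by $O(m_j^{1/2})$, which contributes a further $O(m_j)$.

Over $D_j$ we use the field $W_j=(v(w_j),\frac32y+\beta(w_j))$. By \eqref{eq:affine}, $\dv_TW_j\ge\tl^2$. Over $\partial D_j$,
$$\oint\langle V-W_j,\partial_nu\rangle=\oint v\cdot n+O(m_j+s^2).$$
Add \eqref{eq:FV} for $V$ on $\Omega$ to \eqref{eq:FV} for each $W_j$ over $D_j$. Using \eqref{eq:coercive} we obtain
\begin{equation}\label{eq:almost}
\int_\Omega|\nabla\phi|^2+\sum_j\int_{D_j}\tl^2\le C\int_\Omega|w|\phi^2+C\eta^2\EE^2+C_{\rho_0}(\eps^2+s^2).
\end{equation}

The cone metric is bi-Lipschitz to the plane. Apply its $L^1$ Sobolev inequality to $(\sum\phi^2)^{1/2}$, extended by zero. This gives
$$\int_\Omega|w|\phi^2\le C\rho_0^3\int_\Omega|\nabla\phi|^2+C\sum m_j+C_{\rho_0}(\eps^2+s^2).$$
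For small $\rho_0$, the gradient term is absorbed in \eqref{eq:almost}. Finally $\int_{D_j}e\le C\int_{D_j}\tl^2+Cm_j$ by \eqref{eq:column}. As $\eta$ is arbitrary, \eqref{eq:branch} follows.

\subsection{Proof of Lemma \ref{lem:jacobi}}
By \eqref{eq:outer}, \eqref{eq:branch} and \eqref{eq:nc} with $\rho=\rho_0$, we have $\EE\le C\eps$. So $\phi_k/\EE_k$ subconverges in $C^1_{\rm loc}$ on $S\setminus\omega^{-1}(\PP)$ to a non-zero solution $\phi$ of the Jacobi equation. The definition of $\EE$ bounds its Dirichlet integral. Thus $\phi\in W^{1,2}(S)$, the punctures are removable, and $\phi$ is a smooth Jacobi field.

Divide \eqref{eq:nc} by $\EE^2$ and let $k\to\infty$. Since $\phi$ is bounded and has finite energy, the resulting right side tends to zero with $\rho$. So the normalised excess does not concentrate at any point other than a branch value of $f$.

Let $V$ be admissible. By a partition of unity, we may assume that \eqref{eq:quad} applies to $V$, or that $V$ vanishes near $\PP$. In the second case \eqref{eq:quad} holds with $\chi=1$ and $\eta=0$. Divide \eqref{eq:quad} by $\EE^2$, let $k\to\infty$ and then let $\eta\to0$. By \eqref{eq:KV} and non-concentration, the quadratic part of $K_V$, evaluated on $\phi$, has integral zero. This integral is $\frac d{dt}\big|_{t=0}Q(\Psi_t\circ\pi,\Psi_{t*}\phi)$. \qed

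\section{Expansion of the energy}\label{sec:energy}

We prove Lemma \ref{lem:energy}. Assume $\EE\le Cs$. We write $\approx$ for equality up to $O(s^{2+c})$, where $c>0$ may decrease from line to line.

\subsection{Cores and ends}
Near the branch points of $f$, put $\theta=|w|^{1/2}$ and give $\Sigma$ the metric $\hat g=\theta^2|dw|^2$. Extend these so that elsewhere $\theta\asymp1$ and $\hat g\asymp f^*g$. The second fundamental form of $f$ is $O(1/\theta)$, and its sheets meet at angles at least $c\theta$.

Let $\tilde Z\subset\Sigma$ consist of the projections of the points of $Z$ to the nearby sheets. We use nearest point projections at normal crossings, and the projection along $y$ near branch values.

Where $d\ge Cs$ at a normal crossing, $\sqrt e$ is $C/d$-Lipschitz. Where $\vartheta\ge Cs$ near a branch value, $(e/|w|)^{1/2}$ satisfies a scale invariant H\"older bound, by \eqref{eq:slope}. As $\int e\le Cs^2$, these functions are small once $C$ is large. So in these regions each point is assigned to a sheet.

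Consequently, over the points of $\Sigma$ at $\hat g$-distance at least $s|\log s|^2$ from $\tilde Z$, the surface is a normal graph $\phi$ over a covering with the same degrees as $\pi$. Interior estimates give
\begin{equation}\label{eq:phi}
\dist(\cdot,\tilde Z)\,|\nabla\phi|\le Cs,\qquad |\phi|\le Cs|\log s|,
\end{equation}
with a scale invariant H\"older bound for $\nabla\phi$. Here the distance refers to $f^*g$. The second bound follows by integrating the first along a path to the region of smooth convergence.

After passing to a subsequence, the pigeonhole principle gives $\alpha\in(0,10^{-3})$ such that the interval $[s^{1-\alpha/4},s^{1-20\alpha}]$ contains no $\hat g$-distance between points of $\tilde Z$ and no Euclidean distance between points of $Z'$. So $\tilde Z$ falls into clusters. Call a cluster \emph{central} if it contains a branch point of $f$. At the other clusters, $\theta^3\ge cs^{1-20\alpha}$.

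Delete from $S^2$ the graphical part lying over the complement of the $\hat g$-discs of radius $s^{1-\alpha/3}$ about the clusters. Call the remaining components \emph{cores}, but count all those over one central cluster as a single core. The graphical annuli adjoining a core are its \emph{ends}. There are boundedly many ends, of bounded multiplicity.

At a normal crossing, the cores lie within $Cs^{1-\alpha/3}$ of the finite set $Z\cup f(\tilde Z)$, by \eqref{eq:phi}. So each has diameter at most $s^{1-\alpha/2}$.

Near a branch value, the oscillation of $y$ on a non-central core is also at most $s^{1-\alpha/2}$. Indeed, its part over $\{d\ge M\EE\}$ is covered by $O(|\log s|)$ graphical discs, and on each of them the oscillation is $O(s^{1-\alpha/3})$ by \eqref{eq:slope}. The rest is covered by boundedly many balls of radius $Cs$, by \eqref{eq:column} and Lemma \ref{lem:structure}(b).

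Choose normal coordinates near each core.
\begin{itemize}
\item For a non-central core, consider the affine tangent planes, at the clusters, of the sheets that carry its ends. By the above they have a common point within $Cs^{1-\alpha/2}/\theta$ of the core. Translate this point to the origin. Put $r(R)=R/\theta$, $h^0=0$ and $\kappa=1$, where $\theta$ is evaluated at the cluster.
\item For a central core, take the branch value as origin and use its tangent plane. Put $r(R)=R^{2/3}$, $h^0=\re(c_0w^{3/2})$ and $\kappa=\frac23$.
\end{itemize}
For each end, let $(w,y)$ be the orthogonal splitting of these coordinates along its plane. At a central core they differ from the coordinates of Section \ref{sec:branch} by $O(r^2)=o(s)$.

In the range $|w|=r(R)$ with $s^{1-2\alpha/3}\le R\le s^{1-3\alpha}$, the sheet differs from $h^0$ by $O(s^{1+c})$ in scale invariant norms. The difference is $O(R^2/\theta^3)$ in the first case and $O(R^{4/3})$ in the second. So the end is an $m$-fold graph $y=h^0+\psi$, with $\psi=\phi+O(s^{1+c})$ in the scale invariant $C^1$ norm. By Lemma \ref{lem:structure}(b),
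$$|w|^2|\Delta\psi|\le C\big(|w||\nabla y|^2+|w|^3+s^2/|w|\big)\le Cs^{1+c}.$$

Also $|w||\nabla\psi|\le Cs$, and non-constant Fourier modes decay by a power of $s$ towards the middle of the annulus. Hence for $s^{1-\alpha}\le R\le s^{1-2\alpha}$ the angular derivative of $\psi$ is $O(s^{1+c})$, and $r\psi_r=F+O(s^{1+c})$ for a constant vector $F$. Since $\int|\nabla\psi|^2\le Cs^2$, we obtain
\begin{equation}\label{eq:poh}
P(\psi):=r\oint\big(\tfrac12|\nabla\psi|^2-|\psi_r|^2\big)\approx-\pi m|F|^2,\qquad |F|^2\le\frac{Cs^2}{|\log s|}.
\end{equation}

Inside a central core we also need the Euclidean clusters of $Z'$. Around each of them consider the graphical annuli with Euclidean radii $r(R)=R$, in the same range of $R$. We call these \emph{small ends}. On them $d|\nabla y|\le Cs$ and $\int|\nabla y|^2\le Cs^2$, by \eqref{eq:slope} and \eqref{eq:column}. So \eqref{eq:poh} holds for small ends too, with $\psi=y$.

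We now choose $R\in[s^{1-\alpha},s^{1-2\alpha}]$ so that on every end, small or not,
\begin{equation}\label{eq:hopfsmall}
r\oint\mu\approx0 .
\end{equation}
On an end, $w\circ u$ is uniformly quasiconformal. The part between radii $r<r'$ is thus an annulus in $S^2$ of modulus at least $c\log(r'/r)$. One component of its complement has round diameter at most $C(r/r')^c$.

Take more intervals $[R_i,2R_i]$ than there are ends, separated from each other by fixed powers of $s$. For each end, all but at most one of the corresponding annuli have round diameter $O(s^c)$. So some $i$ works for all ends. By \eqref{eq:smooth}, $\int|\Phi|\approx0$ on these annuli, and averaging over $[R_i,2R_i]$ gives \eqref{eq:hopfsmall}.

\subsection{The scaling identities}
Cut every end which is not small at $|w|=r=r(R)$. Let $\mathcal O\subset S^2$ be the outer region. By Lemma \ref{lem:structure},
$$\int_{\mathcal O}\mu^2\,dA\le Cs^4/R^2\approx0,$$
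so its energy and its area agree to this accuracy.

Let $\mathcal A(t)$ be the area of the graph of $t\phi$ over the base of $\mathcal O$. Then $\mathcal A'(0)=0$, and by \eqref{eq:phi}
$$|\mathcal A'''|\le C\int(|\nabla\phi|+|\phi|/\theta)^3\approx0,\qquad \int|H||\phi|\approx0 .$$
Therefore
$$2\mathcal A(1)-2\mathcal A(0)\approx\mathcal A'(1)\approx-\sum_{\rm ends}\oint\psi\cdot\psi_r .$$

The nearest point projection moves a boundary circle by $\psi\nabla h^0$, to leading order. The area on $f$ enclosed by the projected curve, counted with multiplicity, is thus
$$\approx\pi mr^2+\tfrac12\oint h^0h^0_r+\oint\psi h^0_r .$$
These areas and $\mathcal A(0)$ add up to $E(\omega)$. Put $L=\oint(h^0h^0_r+2\psi h^0_r+\psi\cdot\psi_r)$. Then
\begin{equation}\label{eq:out}
2E(u;\mathcal O)-2E(\omega)\approx-\sum_{\rm ends}(2\pi mr^2+L).
\end{equation}

Let $\mathcal I$ be the inner region belonging to one core. It lies in a ball of radius $Cr$, where the metric is Euclidean up to $O(r^2)$, and $r^4\le CR^{8/3}\approx0$. Apply \eqref{eq:FV} with $X=(\kappa w,y)$. For a non-central core this is the position vector, so it is the same field on all ends. By \eqref{eq:hopfsmall},
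$$2E(u;\mathcal I)\approx(1-\kappa)\int_{\mathcal I}|d(w\circ u)|^2+\sum_{\rm ends}\Big(2\pi m\kappa r^2+\kappa P(y)+\oint y\cdot y_r\Big).$$
The function $h^0$ is harmonic and homogeneous of degree $1/\kappa$. Integrating by parts on the circle gives
$$\kappa P(y)=\kappa P(\psi)+\oint(\psi h^0_r-h^0\psi_r).$$
So each bracket equals $2\pi m\kappa r^2+\kappa P(\psi)+L$. Adding \eqref{eq:out}, we obtain
\begin{equation}\label{eq:sum}
2E(u)-2E(\omega)\approx\sum_{\rm ends}\kappa P(\psi)+\frac13\sum_{\rm central}\Big(\int_{\mathcal I}|d(w\circ u)|^2-2\pi qr^2\Big).
\end{equation}

It remains to treat the last bracket. Remove from $\{|w|<r\}$ the discs of radius $R$ about the Euclidean clusters of $Z'$. Over the rest, $w\circ u$ is a $q$-sheeted covering with conformal distortion $O(\mu+|\nabla y|^2+r^2)$. So $\int|d(w\circ u)|^2$ over this part is $2q$ times the area of the base, up to the integral of the squared distortion. By \eqref{eq:slope} that integral is $O(r^4+s^4/R^2)\approx0$.

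Over a removed disc with centre $w_0$, apply \eqref{eq:FV} with $(w-w_0,0)$. This gives
$$\int|d(w\circ u)|^2\approx2\pi qR^2+\sum P(y),$$
summed over its small ends. Hence the last bracket in \eqref{eq:sum} is, up to $O(s^{2+c})$, the sum of $P(y)$ over the small ends of that core.

By \eqref{eq:poh} we conclude that
$$2E(u)-2E(\omega)\approx-\pi\sum_{\rm ends}\kappa m|F|^2-\frac\pi3\sum_{\text{small ends}}m|F|^2 .$$
The right side lies between $-Cs^2/|\log s|$ and $0$. \qed

\section{Generic metrics}\label{sec:generic}

We prove Lemma \ref{lem:generic}. The transversality argument follows the methods of \cite{BT,M,W19}.

\subsection{Exceptional planes}

\begin{lemma}\label{lem:planes}
Distinct planes through a common line in $\R^3\subset\R^n$ are not exceptional. The exceptional $l$-tuples of planes in $\R^n$ lie in a countable union of submanifolds of positive codimension.
\end{lemma}

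\begin{proof}
In the first case, we can take $e_j=(i\cos t_j,i\sin t_j,1)$ with distinct numbers $c_j=e^{it_j}$, $j\le2l$. Put
$$a=\sum a_j,\qquad a_+=\sum c_ja_j,\qquad a_-=\sum\bar c_ja_j .$$
Then \eqref{eq:null} reads $(a')^2=a_+'a_-'$. So $U=|a_+|^2+|a_-|^2-2|a|^2$ satisfies $\Delta U=4(|a_+'|-|a_-'|)^2$ away from the poles.

Near a pole, $U$ is a smooth function plus $2\re(a\bar b)$ with $b$ holomorphic. The circular mean of $a\bar b$ is a power series in $|z|^2$, so the flux of $\nabla U$ through small circles tends to zero. Hence $|a_+'|=|a_-'|=|a'|$, and $a_+'/a'$ is constant. It equals $c_j$ at each pole of $a_j$, so only one $a_j$ can be non-constant.

For the second assertion, let $\mathcal C_D$ be the set of complex symmetric matrices for which \eqref{eq:null}, with that matrix in place of $(e_i\cdot e_j)$, has a solution of the required kind with degrees at most $D$. By Chevalley's theorem $\mathcal C_D$ is constructible, so its Euclidean closure is algebraic. We claim that every matrix in the closure also has a solution of the required kind.

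Take solutions $a^k$ for a convergent sequence of matrices. For a M\"obius map $M$, let $\mathcal N_M$ be the second largest of the round norms $|d(a_j^k\circ M)|$. Its $L^2$ norm is finite and independent of $M$, so its median is bounded in $M$. After reparametrising and scaling $a^k$, all these medians are at most $1$, and the median for $M=\mathrm{id}$ is at least $\frac12$.

Write $da_j^k=b_j^k\alpha_j^k$, where $b_j^k\to b_j\in[0,\infty]$ and $\alpha_j^k$ converges off a finite set to a non-zero exact rational differential $\alpha_j$. Each $\alpha_j$ has a pole, and all its poles have order at least two. The lower bound on the median shows that at least two $b_j$ are non-zero.

The limit of $\mathcal N_{\rm id}$ cannot dominate $c|z-z_0|^{-2}$ near a point $z_0$, since dilating at $z_0$ would then produce arbitrarily large medians. So all $b_j$ are finite, and the forms $b_j\alpha_j$ have disjoint poles. This proves the claim.

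By the first assertion, there is thus a polynomial which vanishes on $\mathcal C_D$ but not on all Gram matrices of $l$-tuples of planes. The manifold of $l$-tuples of orthonormal $2$-frames is connected. So the tuples arising from $\mathcal C_D$ form a semialgebraic set with empty interior.
\end{proof}

\subsection{Regularity}
Fix $\Sigma$, a metric $g$ and a simple harmonic map $f$. Mark all its branch points $x_j$, with orders $b_j$, and possibly some other points. Regard the map, in $W^{r,2}$ with $r$ large, and the marked points as unknowns. Impose
\begin{equation}\label{eq:system}
\tau_g(f)=0,\qquad \partial_z^if(x_j)=0\quad(1\le i\le b_j).
\end{equation}
We may add one of the following conditions:
\begin{enumerate}
\item[(i)] $\det(\partial_z^2f,\partial_{\bar z}^2f,\partial_z^3f)=0$ at a simple branch point, when $n=3$;
\item[(ii)] a branch point has the same image as another marked point;
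\item[(iii)] $l$ immersed points have the same image, and their tangent planes, read in a local orthonormal frame, lie in a given submanifold of codimension $c\ge0$.
\end{enumerate}
All the finite dimensional conditions involve only the pure derivatives $\partial_z^if$ at marked points, and they are independent as functions of these.

\emph{The cokernel.} Linearise the system, allowing variations $\dot g$ of the metric supported away from the images of the marked points. An element of the cokernel consists of multipliers for the finite dimensional conditions and a distributional section $J$ of $f^*TN$. The linearised tension operator maps $J$ to a sum of terms $\re(\lambda_i\partial_z^i\delta)$ at the marked points.

Let $L$ be the top order occurring at a marked point. The leading term of $J$ there is a non-zero multiple of $\re(\lambda_Lz^{-L})$, or of $\lambda_0\log|z|$ if $L=0$. In particular, the restriction of $J$ to the unmarked points determines the cokernel element.

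For $\dot g$ supported near an injective point, we have $\frac d{dt}\int\operatorname{tr}f_t^*\dot g=0$ when $\partial_tf_t=J$. Taking $\dot g=\varphi g$, with $\varphi$ vanishing on the surface, shows that $J=df(v)$ is tangential. Taking general $\dot g$ then shows that $v$ is conformal. By density this holds at all unmarked points, so $v$ is locally meromorphic.

It follows that the leading term of $J$ is neither logarithmic nor normal. Thus the multipliers of (i) and (iii) vanish, and $v$ has poles only at the branch points, of order at most $2b_j$. The cokernel therefore has dimension at most
$$\dim\mathrm{Conf}(\Sigma)+4\sum b_j .$$
Add a local slice condition for the action of $\mathrm{Conf}(\Sigma)$. This does not enlarge the cokernel, since the orbit directions lie in the kernel.

\emph{The count.} Choose a finite dimensional space $\mathcal V$ of metric variations that realises this cokernel, and project the equations onto the range of the linearisation. For every $g'$ near $g$, the nearby solutions for metrics in $g'+\mathcal V$ then lie in a $C^1$ manifold of dimension at most $\dim\mathcal V+\iota$, where
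$$\iota=\sum_j\big(2-2(n-2)b_j\big)+\iota'.$$
Here $\iota'=0$ without an extra condition, $\iota'=-2$ for (i), $\iota'\le2-n$ for (ii), and $\iota'=2l-n(l-1)-c$ for (iii).

The metrics near $g$ which have a solution in a small closed neighbourhood $\mathcal U$ of the given one form a closed set, by elliptic estimates. If $\iota<0$, this set is nowhere dense by Sard's theorem.

Every failure of (R1) gives $\iota<0$. So does every failure of (R2). For $n\ge5$ any double point suffices. For $n=4$ we use triple points, and double points with $c>0$. For $n=3$ we use quadruple points, triple points with $c>0$, and tangential double points, which have $c=2$. By Lemma \ref{lem:planes} these cases cover all exceptional configurations.

By separability, countably many neighbourhoods $\mathcal U$ suffice. So for a residual set of metrics, all simple harmonic maps are regular.

\subsection{Balanced Jacobi fields}
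In this subsection it does not matter whether tangent planes are exceptional. The other requirements of regularity are open among solutions of \eqref{eq:system}, by \eqref{eq:h}.

Choose a smooth $\chi\ge0$ on $N$, supported near injective points of $f$ and positive somewhere on each component. Put
$$g_a=\big(1+a\chi\dist(\cdot,f(\Sigma))^2\big)g .$$
Then $f$ is harmonic for $g_a$, and $Q$ becomes $Q+aI$ with $I=\int\chi|\phi|^2\,dA$.

\begin{lemma}\label{lem:sard}
For almost every small $a$, no cover of $f$ carries a non-zero balanced Jacobi field for $g_a$.
\end{lemma}

\begin{proof}
Stratify $f(\Sigma)$ by the number of sheets, with the branch values as separate strata. Given finitely many points of $f(\Sigma)$, compositions $\Psi_t$, $t\in\R^j$, of admissible flows move them onto all nearby configurations in the same strata. Countably many such families exhaust all configurations. Up to isomorphism, there are only countably many covers branched over a given finite set. So every cover is isomorphic to some $\Psi_t\circ\pi_0$, with $(\Psi,\pi_0)$ taken from a countable list.

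For one member of the list, consider the smooth function
$$(t,\phi)\longmapsto-\frac{Q(\Psi_t\circ\pi_0,\Psi_{t*}\phi)}{I(\Psi_t\circ\pi_0,\Psi_{t*}\phi)}$$
on the open subset of $\R^j\times W^{1,2}(\pi_0^*\nu)$ where $I>0$. A non-zero balanced Jacobi field for $g_a$ has $I>0$ by unique continuation. It is a critical point of this function, with value $a$.

The Hessian at a critical point is Fredholm. By Lyapunov--Schmidt reduction, the nearby critical values are critical values of a smooth function of finitely many variables. Sard's theorem and separability finish the proof.
\end{proof}

Now let $f$ be regular, and use the system \eqref{eq:system} with its slice condition, for which $\iota=0$. Take $\mathcal U$ as above and a compact set $\mathcal K$ of covers. Let $\mathcal B$ be the set of nearby metrics having a solution in $\mathcal U$ with a non-zero balanced Jacobi field on some cover in $\mathcal K$.

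The set $\mathcal B$ is closed. Indeed, solutions and normalised Jacobi fields subconverge smoothly. Every admissible field of the limit is a smooth limit of admissible fields, as one sees by straightening the sheets locally. So the balancing condition passes to the limit.

Suppose that $\mathcal B$ has interior. By Sard's theorem, some interior point is a regular value for the projection of the manifold constructed above. For this metric there are finitely many solutions in $\mathcal U$. Each nearby metric has at most one solution near each of them, and no other solution in $\mathcal U$.

So $\mathcal B$ is locally a finite union of closed sets, one for each solution. Each of these has empty interior by Lemma \ref{lem:sard}, which is a contradiction. Countably many pairs $(\mathcal U,\mathcal K)$ suffice, and Lemma \ref{lem:generic} follows. \qed

\end{document}
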